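\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.3in]{geometry}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{subsection}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\A}{\mathbb A}
\newcommand{\bP}{\mathbf P}\newcommand{\bI}{\mathbf I}\newcommand{\bH}{\mathbf H}
\newcommand{\bY}{\mathbf Y}\newcommand{\ba}{\mathbf a}
\newcommand{\CD}{\mathcal D}\newcommand{\CA}{\mathcal A}\newcommand{\CT}{\mathcal T}
\newcommand{\CO}{\mathcal O}\newcommand{\CE}{\mathcal E}\newcommand{\CL}{\mathcal L}
\newcommand{\fX}{\mathfrak X}\newcommand{\fm}{\mathfrak m}\newcommand{\fa}{\mathfrak a}
\newcommand{\eG}{\mathsf G}\newcommand{\wt}{\widetilde}
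\DeclareMathOperator{\Spec}{Spec}\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Gal}{Gal}\DeclareMathOperator{\Fil}{Fil}

\begin{document}

\title{$p$-adic lattices and global moduli spaces of shtukas}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For large $p$, we attach to a cocompact lattice in a $p$-adic group of rank at least two smooth proper Deligne--Mumford stacks over $\bar{\mathbb F}_p$ which carry versal families of $p$-adic shtukas. The construction uses neither a Shimura datum nor abelian varieties. It gives Igusa varieties for definite groups of all types, including $E_8$ over $\Q$, for every Newton point whose value on each root is less than $1$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Over a global function field, every reductive group and every bound on the modifications give rise to a moduli space of shtukas. Over a number field one has Shimura varieties, which Scholze \cite{Sch} proposes to regard as moduli spaces of shtukas over $\Z$. Pappas and Rapoport gave this idea a precise form at one prime: an integral model should carry a $p$-adic shtuka, and its formal completions should be the deformation spaces of that shtuka, cf.\ \cite[Conj.~4.2.2]{PR}. They constructed such models in the Hodge type case. For arbitrary Shimura data at almost all primes, see \cite{BST,MY}.

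In these works the complex variety is given in advance. The local condition, however, only mentions shtukas, and in characteristic $p$ it makes sense for any group and any bound. Do the global spaces exist when there is no Hermitian symmetric domain to start from?

One limitation is visible locally. The formal neighborhoods of the perfect Igusa variety of a class $[b]\in B(G)$ are homogeneous under a group built from Banach--Colmez spaces of slopes $\langle\alpha,\nu_b\rangle$, where $\alpha$ runs through the positive roots, cf.\ \cite[\S4]{CS}, \cite[III.5]{FS}. These spaces come from formal groups only for slopes $\le1$. For Shimura varieties this bound holds by \cite[Lem.~4.2.6]{PR}. In this paper we show that, for groups of rank at least two and for large $p$, the strict inequality
\begin{equation}\label{slope}
\langle\alpha,\nu_b\rangle<1\quad\text{for all roots }\alpha
\end{equation}
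is sufficient for existence.

\subsection{Results on shtukas}
Let $k=\bar{\mathbb F}_p$. Let $G$ be a simply connected semisimple group over $\Q_p$ which splits over $\breve\Q_p$. Fix a $\sigma$-stable alcove $\ba$ in the apartment of a $\breve\Q_p$-split maximal $\Q_p$-torus $T$. For a vector $v$ in this apartment put $\|v\|=\max_\alpha|\alpha(v)|$.

\begin{definition}
A word $(s_1,\dots,s_d)$ in the simple affine reflections is \emph{short} if there are points $x_i$ in the interior of the wall of $\ba$ fixed by $s_i$ such that
\[
\textstyle\sum_{i=1}^d\|x_i-x_{i+1}\|<1,\qquad\text{where } x_{d+1}=\sigma(x_1).
\]
\end{definition}

Let $I$ and $P_{x_i}$ be the Witt vector positive loop groups of the parahorics attached to $\ba$ and $x_i$. Consider chains of Iwahori torsors $\CE_1,\dots,\CE_d,\CE_{d+1}=\sigma^*\CE_1$ in which $\CE_i$ and $\CE_{i+1}$ have relative position $\le s_i$. They form the perfect stack $[\prod P_{x_i}/I^d]$, comp.\ \cite{XZ}. By \cite[Thm.~2.3.8]{PR}, such a chain gives a shtuka in the sense of Scholze.

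For a short word we define a deperfection $\CD$ of this stack, and call its points \emph{displays}. For $S\subset[d]=\{1,\dots,d\}$, let $\CD_S\subset\CD$ be the closed substack where $\CE_i=\CE_{i+1}$ for all $i\notin S$.

\begin{theorem}[see Propositions \ref{frob}, \ref{slice} and \ref{tube}]
The Frobenius morphism of $\CD_S$ is finite locally free of degree $p^{|S|}$. Every $k$-point of $\CD$ has a universal deformation over $k[\![t_1,\dots,t_d]\!]$. This ring also represents the deformations of the underlying chain of torsors over perfectoid rings.
\end{theorem}

We call a display $X\to\CD_S$ \emph{versal} if it is relatively perfect, i.e., if the Frobenius of $X$ is the base change of the Frobenius of $\CD_S$. The completed local rings of $X$ are then universal deformation rings. This is our version of condition c) in \cite[Conj.~4.2.2]{PR}.

\subsection{Results on lattices}
We fix a short word and make two assumptions.
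\begin{itemize}
\item[(R)] Every $\Q_p$-simple factor of $G$ has $\Q_p$-rank at least $2$.
\item[(P)] We have $p>\dim G+1$ and $p>3\cdot6^d$.
\end{itemize}
Call $S$ \emph{spherical} if the $\sigma$-conjugates of the $s_i$, $i\in S$, generate a finite group. By (R), every $S$ with $|S|\le2$ is spherical. A spherical $S$ determines a $\sigma$-stable parahoric $P_S$ and a compactified Deligne--Lusztig variety $\Delta_S$, cf.\ \S\ref{ss:sph}. In \S\ref{ss:lb} we define an explicit class $\CL\in\Pic(\CD)\otimes\Q$.

\begin{theorem}\label{main}
Assume {\rm(R)} and {\rm(P)}. Let $\Gamma\subset G(\Q_p)$ be a torsion-free cocompact lattice. There is a smooth proper Deligne--Mumford stack $X=X_\Gamma$ over $k$ of pure dimension $d$, with a display $X\to\CD$, such that the strata $X_S=X\times_\CD\CD_S$ have the following properties.
\begin{itemize}
\item[a)] The display is versal. In particular, $X_S$ is smooth of dimension $|S|$.
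\item[b)] For spherical $S$, there are compatible identifications over $\CD_S$,
\[
X_S=\Gamma\backslash G(\Q_p)\times^{P_S^\sigma}\Delta_S .
\]
\item[c)] Each $X_S$ has trivial stabilizers outside codimension $2$, and $\CL$ is ample on the coarse space of $X$.
\end{itemize}
These data are unique up to unique isomorphism. For $\Gamma'\subset\Gamma$ of finite index, the evident maps on the spherical strata extend uniquely to a finite \'etale morphism $X_{\Gamma'}\to X_\Gamma$ over $\CD$.
\end{theorem}

Property b) has the form of the uniformization of a basic locus, comp.\ \cite[Thm.~1.3.3]{PR}. The theorem says that the rest of the space can be built from these strata. In Mustafin's uniformization \cite{Mu} the whole special fiber is uniformized. Here the uniformized strata can have large codimension.

\subsection{Results on Igusa varieties}

\begin{theorem}[see \S\ref{s:ig}]\label{igusa}
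Let $\eG$ be a simply connected semisimple group over $\Q$ with $\eG(\mathbb R)$ compact. Let $p>6^{\dim\eG}$, and assume that $G=\eG_{\Q_p}$ splits over $\breve\Q_p$ and satisfies {\rm(R)}. Let $[b]\in B(G)$ satisfy \eqref{slope}. Then there are a short word of length $\langle2\rho,\nu_b\rangle$ and a tower $(X_{K^p})$ of stacks as in Theorem \ref{main}, indexed by the neat compact open subgroups $K^p\subset\eG(\A_f^p)$, with the following properties.
\begin{itemize}
\item[a)] The transition maps are finite \'etale, and $\eG(\A_f^p)$ acts on the tower and on its display. The stratum of dimension zero is $\eG(\Q)\backslash\eG(\A_f)/I^\sigma K^p$.
\item[b)] On the open stratum the shtuka is geometrically constant, in the class $[b]$. Its trivializations form a pro-\'etale torsor under a compact open subgroup of $J_b(\Q_p)$. All sufficiently deep finite levels of this torsor are smooth affine varieties of dimension $\langle2\rho,\nu_b\rangle$.
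\item[c)] If $\nu_b$ is non-trivial on each $\Q_p$-simple factor of $G$, then all $X_{K^p}$ are connected.
\end{itemize}
\end{theorem}

The varieties in b) are the analogues of Mantovan's Igusa varieties \cite{Ma}.

\begin{example}\label{E8}
Let $\eG$ be the definite form of $E_8$ over $\Q$, and let $\theta$ be the highest root. The points $\nu=\frac n{30}\omega_4^\vee$ are Newton points, with $\langle\theta,\nu\rangle=n/5$ and $\langle2\rho,\nu\rangle=9n$. Hence, for almost all $p$, we obtain connected towers of dimensions $9$, $18$, $27$ and $36$ with an action of $E_8(\A_f^p)$. In the last two cases, the slopes of $b$ in any non-trivial representation span an interval of length at least $6/5$. These isocrystals therefore do not come from $p$-divisible groups, even after a twist.
\end{example}

\begin{example}
Let $\eG=\mathrm{Res}_{F/\Q}H$, where $F$ is totally real of degree $f$. Let $p$ be a large prime inert in $F$, with $H_{F_p}$ split and simple of rank $\ge2$. The theorem applies to the $\mu$-ordinary class of every dominant cocharacter $\mu$ of $H$ with $\langle\theta,\mu\rangle<f$, minuscule or not.
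\end{example}

Let us compare this with earlier work. The closest results are those of B\"ultel. He constructs abelian schemes in characteristic $p$ with prescribed semisimple monodromy \cite{Bu1}, and he describes Shimura varieties with many compact factors, including exceptional ones, by means of unitary Shimura varieties modulo $p$ \cite{Bu2}. Partofard \cite{Pa} builds Igusa stacks in the latter setting. These constructions pass through abelian schemes, and so cannot reach the last two cases of Example \ref{E8}. The Igusa stacks of \cite{DHKZ} and the exotic isomorphisms of \cite{XZ,HS} concern spaces obtained from Shimura varieties. Our displays are modelled on those of B\"ultel and Pappas \cite{BP}, and shortness takes the place of their adjoint nilpotence condition.

We now explain the proof of Theorem \ref{main}. The strata are constructed by induction on $S$. Suppose that $|S|\ge3$ and that the boundary of $X_S$ is known. Versality lets us thicken this boundary to a regular formal stack, by Kato's method of lifting relatively perfect morphisms \cite{Ka}. The boundary supports a divisor with ample normal bundle. We can therefore fill in the interior, as Rossi \cite{Ro} and Andreotti--Siu \cite{AS} do for pseudoconcave complex spaces, and extend the display by the Lefschetz theory of \cite{SGA2}. This leaves finitely many singular points, where a Shimura variety could have cusps.

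The main step, Theorem \ref{reg}, shows that these points are tame quotient singularities. It uses the theorem of Hochster and Huneke on absolute integral closures, the theorems of Deligne and Sen on ramification groups, and a computation with Witt vectors.

We should also say what is not proved. We do not treat small primes, groups of rank one, or Newton points with $\langle\alpha,\nu_b\rangle=1$ for some root. We work only in characteristic $p$, and we construct neither Hecke correspondences at $p$ nor a description of all $k$-points. In particular, we do not settle \cite[Conj.~4.2.2]{PR}.

\medskip
\noindent{\bf Notations:}
We write $W=W(k)$. For a $k$-algebra $A$, the operators $F$ and $V$ on $W(A)$ satisfy $FV=VF=p$. Torsors and quotient stacks refer to the fpqc topology. We put $K=k(\!(s)\!)$, and $C$ is its completed algebraic closure, with valuation ring $O_C$ and maximal ideal $\fm_C$.

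\section{Shtukas and displays}

\subsection{Deperfections of parahoric groups}
Choose a Chevalley model $G_W$ of $(G,T)$ over $W$. It gives the apartment an origin. The ring $\CO(G_W)$ is graded by the characters $\lambda$ of $T$, which acts by conjugation. As $G$ is simply connected, $P_x$ is the full stabilizer of $x$. Thus, for perfect $R$,
\[
P_x(R)=\{g\in G(W(R)[1/p])\mid f(g)\in p^{\lceil-\lambda(x)\rceil}W(R)\text{ for all $\lambda$ and all $f$ of weight }\lambda\}.
\]
For a reduced $k$-algebra $A$ and $r,c\in\mathbb R$, put
\[
N^c_r(A)=\Big\{\sum_{m\ge-r}p^m[z_m]\in W(A^{\rm perf})[1/p]\ \Big|\ z_m^{p^{\lfloor m+r+c\rfloor}}\in A\Big\}.
\]
This equals $p^{m_0}\sigma^{-e}W(A)$, with $m_0=\lceil-r\rceil$ and $e=\lfloor m_0+r+c\rfloor$. Hence it is a $W$-module. Since $m_0+r\ge0$, we also have
\begin{equation}\label{mult}
N^c_r(A)\cdot N^c_{r'}(A)\subset N^c_{r+r'}(A).
\end{equation}

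Let $x$ lie in the interior of a wall of $\ba$, with simple affine root $a_x$. Let $g$ be the universal point of $P_x$. Let $A\subset\CO(P_x)$ be the smallest $k$-subalgebra such that $f(g)\in N^c_{\lambda(x)}(A)$ for all homogeneous $f$, where $\lambda$ is the weight of $f$. The comultiplication and the antipode of $\CO(G_W)$ respect the grading, so $A$ is a Hopf subalgebra by \eqref{mult}. We obtain a connected reduced group scheme $\bP_{x,c}=\Spec A$ with perfection $P_x$. Let $\bI_{x,c}$ be its reduced closed subgroup with perfection $I$.

On the big cell of $G$ we have root coordinates $z_\alpha$ and torus coordinates $t_j$. Write $z_\alpha=\sum p^m[\xi_{\alpha+m}]$, and expand $t_j-1$ in the same way. This gives functions $\xi_a$, where $a$ is an affine root or, for the torus, a constant $m\ge0$ counted with multiplicity $\dim T$.

\begin{lemma}\label{coord}
{\rm a)} An open neighborhood of $\bI_{x,c}$ in $\bP_{x,c}$ is the product of a torus and an infinite affine space, with coordinates $\xi_a^{p^{\lfloor a(x)+c\rfloor}}$ for $a(x)\ge0$. In it, $\bI_{x,c}$ is the zero locus of the coordinate with $a=-a_x$.

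{\rm b)} For $c'\ge c$, the identity of $P_x$ descends to a faithfully flat map $\bP_{x,c}\to\bP_{x,c'}$. For $c'=c+1$ this is the relative Frobenius.

{\rm c)} If $c'\ge c+\|x-x'\|$, the identity of $I$ descends to $\bI_{x,c}\to\bI_{x',c'}$. The map $\sigma$ descends to $\bI_{x,c}\to\bI_{\sigma(x),c-1}$.
\end{lemma}

\begin{proof}
The big cell is the non-vanishing locus of a function $\Delta$ of weight $0$. The coordinates $z_\alpha$ and $t_j^{\pm1}$ are homogeneous generators of $\CO(G_W)[1/\Delta]$. So \eqref{mult} gives the stated coordinates on the locus where $\Delta(g)$ is a unit. The rest of a) is the Iwahori decomposition. Part b) holds because an inclusion of Hopf algebras over a field is faithfully flat. The first assertion of c) follows by comparing exponents in a). Finally, $\sigma$ carries a system of coordinates at $x$ to one at $\sigma(x)$, and raises Teichm\"uller coordinates to the $p$-th power.
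\end{proof}

By a), the quotient of $\bP_{x,c}$ by a reduced Moy--Prasad subgroup is of finite type. Hence $\bP_{x,c}$ is a countable inverse limit of smooth groups with smooth transition maps. The group $\bI_{x,c}$ is pro-solvable, and $\bI_{x,c}\backslash\bP_{x,c}$ is a smooth proper curve.

\subsection{The stack of displays}
Fix a short word with its points $x_i$. Choose $\epsilon>0$ and real numbers $c_i$ such that
\[
c_i\ge c_{i+1}+\|x_i-x_{i+1}\|+\epsilon,\qquad\text{where }c_{d+1}=c_1-1.
\]
We regard these choices as part of the word. For $u\in\mathbb R$, put $\bP_i^u=\bP_{x_i,c_i+u}$ and $\bI_i^u=\bI_{x_i,c_i+u}$, with indices modulo $d$. Lemma \ref{coord} gives homomorphisms
\begin{equation}\label{phi}
\phi_i\colon\bI^u_{i+1}\to\bI^{u+\epsilon}_{i+1}\to\bI_i^u ,
\end{equation}
which are induced by the identity for $i<d$ and by $\sigma$ for $i=d$. We let $\bH^u=\prod_i\bI_i^u$ act on $\bY_S^u=\prod_{i\in S}\bP_i^u\times\prod_{i\notin S}\bI_i^u$ by
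\[
(h\cdot g)_i=h_i\,g_i\,\phi_i(h_{i+1})^{-1},
\]
and set $\CD^u_S=[\bY^u_S/\bH^u]$. We omit $u$ if $u=0$, and we omit $S$ if $S=[d]$.

\begin{proposition}\label{frob}
The Frobenius of $\CD_S$ is representable and finite locally free of degree $p^{|S|}$.
\end{proposition}

\begin{proof}
The relative Frobenius is $\CD^0_S\to\CD^1_S$. We factor it into maps $\CD_S^u\to\CD_S^{u'}$ with $u<u'\le u+\epsilon$. Let $\mathbf N_i$ be the kernel of $\bI_i^u\to\bI_i^{u'}$. The base change of our map to $\bY_S^{u'}$ is $[\bY^u_S/\prod\mathbf N_i]$. By \eqref{phi}, $\phi_i$ kills $\mathbf N_{i+1}$, so this action is by left translations.

For $i\notin S$ we have $\mathbf N_i\backslash\bI_i^u=\bI_i^{u'}$. For $i\in S$, the map $\mathbf N_i\backslash\bP_i^u\to\bP_i^{u'}$ is a base change of the finite flat map of curves $\bI_i^u\backslash\bP_i^u\to\bI_i^{u'}\backslash\bP_i^{u'}$. As $u$ runs from $0$ to $1$, these maps of curves compose to the Frobenius, which has degree $p$.
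\end{proof}

Let $\eta_i\colon\A^1\to\bP_i$ be the coordinate axis of $-a_{x_i}$. For a $k$-algebra $B$, a point $y=(g_i)\in\bY_S(B)$ and $t\in\A^S$, let $y(t)$ be obtained by replacing $g_i$ by $\eta_i(t_i)g_i$ for $i\in S$.

\begin{proposition}\label{slice}
The morphism $\bH_B\times\A^S_B\to\bY_{S,B}$, $(h,t)\mapsto h\cdot y(t)$, is formally \'etale. In particular, $y(t)$ over $B[\![t]\!]$ is a universal deformation of the display $y$.
\end{proposition}

\begin{proof}
Let $\fa$ be an ideal of square zero in a $B$-algebra $B'$. Write $\bP_i(\fa)$ for the abelian group of points congruent to $1$ modulo $\fa$, and similarly for $\bI_i$ and $\bH$. Since $\bH$ is formally smooth, it suffices to show for $t\in B'^S$ that $(h,\tau)\mapsto h\cdot y(t+\tau)$ is a bijection from $\bH(\fa)\times\fa^S$ to the set of points congruent to $y(t)$. After right translation by $y(t)^{-1}$, the $i$-th component of this map is
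\[
\big(h_i+\zeta_i(\tau_i)\big)-\mathrm{Ad}(y(t)_i)\,\phi_i(h_{i+1}),\qquad \zeta_i(\tau_i)=\eta_i(t_i+\tau_i)\eta_i(t_i)^{-1},
\]
where $\zeta_i$ is omitted for $i\notin S$. By Lemma \ref{coord}, the first summand is bijective.

Let $\Fil_u$ be the kernel of $\bP_i(\fa)\to\bP_i^u(\fa)$. It is stable under $\mathrm{Ad}$. We have $\Fil_0=0$, and $\Fil_1$ is everything. In coordinates, $\Fil_u$ consists of the directions whose exponent increases between $0$ and $u$. All coordinates of one root group increase their exponents at the same values of $u$. Hence the projection $h_i+\zeta_i(\tau_i)\mapsto h_i$ preserves $\Fil_u$. By \eqref{phi}, the second summand maps $\Fil_{u+\epsilon}$ into $\Fil_u$. Our map is therefore a bijection composed with a unipotent map.
\end{proof}

A relatively perfect morphism is formally \'etale, because the Frobenius of $B'$ factors through $B'/\fa$. If a Noetherian $X$ carries a versal display $X\to\CD_S$, its Frobenius is finite locally free of degree $p^{|S|}$. By Kunz's theorem \cite{Ku}, $X$ is then regular, of dimension $|S|$ at each $k$-point.

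\begin{lemma}\label{tame}
Assume $p>\dim G+1$. Let a finite group $A$ act faithfully on $k[\![t]\!]$, compatibly with a universal deformation of $y\in\bY_S(k)$. Then $A$ embeds into $\bH(k)$, has order prime to $p$, and embeds into the maximal torus quotient of $\bH$.
\end{lemma}

\begin{proof}
By universality, an element which acts trivially on the display $y$ acts trivially on $k[\![t]\!]$. Hence $A\subset\bH(k)=I(k)^d$. The group $G(\breve\Q_p)$ has no element of order $p$: its center has order prime to $p$, and $\zeta_p$ has degree $p-1>\dim G$ over $\breve\Q_p$. Finally, a finite subgroup of a pro-unipotent $k$-group is a $p$-group.
\end{proof}

\subsection{Deformations over perfectoid rings}
Gleason \cite{Gl} describes the formal completion of a moduli space of shtukas as a quotient: one takes the matrices congruent to a given one modulo some $[\varpi]$, up to Frobenius conjugation by matrices congruent to $1$, comp.\ \cite[\S3.4]{PR}. We show that the corresponding quotient for chains is $\mathrm{Spd}\,k[\![t_1,\dots,t_d]\!]$. This is not used in the sequel.

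Let $(R,R^+)$ be perfectoid over $k$. Let $\widehat P_{x_i}\subset P_{x_i}(R^+)$ and $\widehat I\subset I(R^+)$ consist of the elements congruent to $1$ modulo $[\varpi]$, for some pseudo-uniformizer $\varpi$.

\begin{proposition}\label{tube}
For $y=(g_i)\in\bY(k)$, the map $(h,\tau)\mapsto h\cdot y(\tau)$ is a bijection
$\widehat I^{\,d}\times(R^{\circ\circ})^d\to\prod_i\widehat P_{x_i}g_i$.
\end{proposition}

\begin{proof}
An element $y'$ of the target has the same image as $y$ in $\bY(R^+/\varpi)$, for a suitable $\varpi$. By Proposition \ref{slice}, we have $y'=h\cdot y(\tau)$ for a unique pair $(h,\tau)$ which is trivial modulo a pseudo-uniformizer. We must show that $h\in\widehat I^{\,d}$. After replacing $\varpi$ by a root, $y'_i$ and $y(\tau)_i$ are both congruent to $g_i$ modulo $[\varpi]$.

Let $\mathfrak K_i^u\subset P_{x_i}(R^+)$ be the product of two normal subgroups: the kernel of reduction modulo $[\varpi]$, and the kernel of $\bP^u_i(R^+)\to\bP_i^u(R^+/\varpi)$. Each of these is described by requiring the Witt vectors $z_\alpha$ and $t_j-1$ to lie in certain submodules, and $\mathfrak K_i^u$ is described by the sums of these submodules. Comparing exponents gives $\phi_i(\mathfrak K_{i+1}^{u+\epsilon}\cap I)\subset\mathfrak K_i^u$. Now $h_i\in\mathfrak K^0_i$ and $h_i=y_i'\,\phi_i(h_{i+1})\,y(\tau)_i^{-1}$. By induction, $h_i\in\mathfrak K_i^{-n\epsilon}$ for all $n$. Modulo any fixed power of $p$, the second submodule is contained in the first for $u\ll0$. Hence $h_i\equiv1$ modulo $[\varpi]$.
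\end{proof}

\subsection{Line bundles}\label{ss:lb}
We view $\chi\in X^*(T)$ as a character of $I$. A $p$-power of the character $h\mapsto\chi(h_i)$ is defined on $\bH$, so we obtain a class $\lambda_i(\chi)\in\Pic(\CD)\otimes\Q$. The character $h\mapsto\chi(\sigma(h_1))$ has class $\lambda_{d+1}(\chi)=p\,\lambda_1(\sigma^{-1}\chi)$. Let $D_i=\CD_{[d]\smallsetminus\{i\}}$. Let $\delta_i$ be the class of the divisor of $\xi_{-a_{x_i}}$, which is a positive rational multiple of $D_i$. We set
\[
\CL=\textstyle\sum_{i=1}^d6^{-i}\delta_i .
\]

\begin{lemma}\label{lb}
On $\CD_S$, every class $\lambda_j(\chi)$ is a rational combination of the $\delta_i$, $i\in S$. If $p>3\cdot6^d$, then $\CL$ is such a combination with positive coefficients.
\end{lemma}

\begin{proof}
Let $\alpha_i$ be the gradient of $a_{x_i}$. Consider the function $h\dot s_ih'\mapsto\chi(h)\,(s_i\chi)(h')$ on $I\dot s_iI$. A computation in $\mathrm{SL}_2$ gives its divisor on $P_{x_i}$, and shows
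\[
\lambda_{i+1}(s_i\chi)=\lambda_i(\chi)\pm\langle\chi,\alpha_i^\vee\rangle\delta_i .
\]
On $\CD_S$ we have in addition $\lambda_{j+1}=\lambda_j$ for $j\notin S$, and hence $\delta_j=\pm\lambda_j(\alpha_j)$.

Let $\beta$ be a root. By these relations, $\lambda_{i+1}(\beta)=\lambda_i(\beta')+n\delta_i$ for a root $\beta'$, where $|n|\le3$, and $n=0$ if $i\notin S$. Also $\lambda_1(\beta)=p^{-1}\lambda_{d+1}(\sigma\beta)$. Starting from $\lambda_j(\beta)$, we go around the cycle until we return to a multiple $p^{-r}\lambda_j(\beta)$, and solve. This gives $\lambda_j(\beta)=\sum_{i\in S}n_i\delta_i$, with $|n_i|\le3p/(p-1)$ for $i<j$ and $|n_i|\le3/(p-1)$ for $i\ge j$. The first assertion follows. If $p>3\cdot 6^d$, the coefficient of $\delta_i$ in $\CL$ is at least
\[
6^{-i}-4\sum_{j>i}6^{-j}-\frac3{p-1}\sum_{j<i}6^{-j}\ >\ \frac15\Big(6^{-i}-\frac3{p-1}\Big)\ge0.\qedhere
\]
\end{proof}

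\section{Automorphisms of displays}

Fix $y=(g_i)\in\bY(k)$, and let $\CA\subset\bH$ be its scheme-theoretic stabilizer.

\subsection{The structure of $\CA$}
For coprime integers $m,n\ge1$, let $\Theta_{m,n}$ be the kernel of $F^m-V^n$ on the group scheme of Witt vectors. This endomorphism is bijective on points with values in perfect fields. Hence it is faithfully flat, $\Theta_{m,n}$ is an inverse limit of successive extensions of $\alpha_p$, and
\begin{equation}\label{H1}
H^1(\Spec A,\Theta_{m,n})=W(A)/(F^m-V^n)W(A).
\end{equation}

\begin{proposition}\label{aut}
The group $\CA$ is an inverse limit of finite group schemes, and $\CA(k)$ is a compact $p$-adic Lie group. The neutral component has a finite central series $\CA^\circ=\CA_1\supset\CA_2\supset\cdots$ in which each $\CA_j/\CA_{j+1}$ is a closed subgroup of a finite product of groups $\Theta_{m,n}$.
\end{proposition}

\begin{proof}
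For $N\gg0$, the map $\sigma^N$ on universal points defines homomorphisms $\varrho\colon\bP_i(A)\to G(W(A)[1/p])$ for all $k$-algebras $A$. A Witt vector is killed by $p^r$ if and only if it is killed by $F^r$. Since $\CO(G_W)$ is finitely generated, each element of $\ker\varrho$ is killed by a power of Frobenius.

For $h\in\CA(A)$, the element $\varrho(h_1)$ determines all $\varrho(h_i)$. It is fixed by $\varphi=\mathrm{Ad}(b)\sigma$, where $b=\varrho(g_1)\cdots\varrho(g_d)$. By Proposition \ref{frob}, the Frobenius of $\CA$ is injective. So $h\mapsto\varrho(h_1)$ is an injection
\[
\CA(A)\hookrightarrow G(W(A)[1/p])^{\varphi=1}.
\]
If $A$ is an algebraically closed field, the target is $J_b(\Q_p)\subset G(\breve\Q_p)$. Hence $\CA(A)=\CA(k)$, and this is a compact subgroup of $J_b(\Q_p)$. This proves the first assertion.

The $\varphi$-invariants of a simple isocrystal tensored with $W(A)$ form a group
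\[
\{z\in W(A)[1/p]\mid F^rz=p^nz\},\qquad r\ge1,\ \gcd(r,n)=1.
\]
After multiplying $z$ by a power of $p$, we may assume that the equation holds in $W(A)$. There are four cases.
\begin{itemize}
\item If $n<0$, then $z\in\bigcap_jp^jW(A)=0$.
\item If $n=0$ and $\Spec A$ is connected, the group is $\Q_p$.
\item If $n\ge r$, then $(1-p^{n-r}V^r)F^rz=0$. So $F^rz=0$, and the group is zero.
\item If $0<n<r$, then $(F^{r-n}-V^n)F^nz=0$. So the group is $\Theta_{r-n,n}(A)[1/p]$.
\end{itemize}
Moreover, $\Theta_{m,n}(A)$ has no $p$-torsion, since $Fz=0$ implies $V^nz=0$ for its elements.

We apply this to the universal point $h$ of $\CA^\circ$, in a faithful representation of $G$. The slope zero component of $\varrho(h_1)-1$ is constant, hence zero, and the components of positive slope vanish. So $\varrho(h_1)$ lies in the unipotent radical $U$ of the parabolic defined by the negative slopes. The group $U$ has a $\varphi$-stable central series $(U_j)$ whose quotients are isocrystals of negative slope.

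Suppose that $\CA_j$ maps into $U_j$. A $p$-power multiple of the image of its universal point in $U_j/U_{j+1}$ is a morphism from $\CA_j$ to a product of groups $\Theta_{m,n}$. As these have no $p$-torsion, this morphism is a homomorphism, and its kernel $\CA_{j+1}$ is the preimage of $U_{j+1}$.
\end{proof}

\begin{lemma}\label{flat}
If the orbit map $o\colon\bH\to\bY_S$ of $y\in\bY_S(k)$ is dominant, then it is flat.
\end{lemma}

\begin{proof}
The domain $\CO(\bY_S)$ is a filtered union of finitely generated $\bH$-stable subalgebras. In the spectrum of each of them the orbit of $y$ is dense, hence open. So $\CO(\bH)$ is flat over each of them, and therefore over their union.
\end{proof}

\subsection{Extension of torsors}
Put $B^\circ=O_C[\![z]\!]$ and $B=B^\circ[1/s]$. The Gauss norm is multiplicative, so $B^\circ$ is integrally closed in $B$. Thus a $B$-point of a scheme integral over $B^\circ$ is a $B^\circ$-point. The same holds for $k[\![s]\!]\subset K$. We will apply this to isomorphisms and reductions of torsors under profinite group schemes.

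For an integer $c\ge2$, let $j_c\colon K\to B$ be given by $s\mapsto s+s^cz$. We call a torsor over $K$ \emph{bounded} if its pull-back under some $j_c$ extends to $B^\circ$.

\begin{lemma}\label{witt}
A bounded $\Theta_{m,n}$-torsor over $K$ extends to $k[\![s]\!]$.
\end{lemma}

\begin{proof}
By \eqref{H1}, the torsor is given by some $\omega\in W(K)$. We have $W(K)=W(k[\![s]\!])\oplus W(\mathfrak n)$ with $\mathfrak n=s^{-1}k[s^{-1}]$, so we may assume $\omega\in W(\mathfrak n)$. Modulo $F^m-V^n$, the operators $F^{m+1}$ and $V^{n+1}$ are divisible by $p$. By successive approximation we may therefore assume
\[
\omega=\sum_e\Big(\sum_{j=0}^mF^j\big(x_{e,j}[s]^e\big)+\sum_{j=1}^{n-1}V^j\big(x_{e,-j}[s]^e\big)\Big).
\]
Here $e$ runs through the negative integers prime to $p$, and $x_{e,j}\in W$ tends to $0$ as $e\to-\infty$. Put $\pi=p^{1/(m+n)}$ and
\[
\ell_e=\sum_{j=0}^m\pi^{nj}x_{e,j}+\sum_{j=1}^{n-1}\pi^{mj}x_{e,-j}\in W[\pi].
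\]
The exponents of $\pi$ are distinct modulo $m+n$. It thus suffices to show that all $\ell_e$ vanish.

An element of $W(C[\![z]\!])$ has a unique expansion $w=\sum w_r[z]^r$. Here $r\in\Z[1/p]_{\ge0}$, and $w_r\in W(C)$ is divisible by the denominator of $r$. Define
\[
\vartheta(w)=\sum_{j\in\Z}\pi^{nj}\sigma^{-j}(w_{p^j})\in W(C)[\pi].
\]
The series converges for $j\to\infty$ since $n>0$, and for $j\to-\infty$ since $m>0$. We have $\vartheta F=\pi^n\vartheta$ and $\vartheta V=\pi^m\vartheta$, so $\vartheta$ kills the image of $F^m-V^n$. It maps $W(B^\circ)$ into $W(O_C)[\pi]$. By boundedness, $\vartheta(j_c\omega)\in W(O_C)[\pi]$.

Let $\kappa_{e,j}\in\Z_p$ be the coefficient of $[z]^{1/p^j}$ in $[1+z]^e$. From $j_c[s]^e=[s]^e[1+s^{c-1}z]^e$ we get, with $\sigma(\pi)=\pi$,
\[
\vartheta(j_c\omega)=\sum_e\sum_{j\in\Z}\pi^{-nj}\,\kappa_{e,j}\,\sigma^j(\ell_e)\,[s]^{ep^j+c-1}.
\]
The exponents of $[s]$ are pairwise distinct, and the negative powers of $s$ are linearly independent over $k$ in $C/O_C$. Hence $\kappa_{e,j}\,\sigma^j(\ell_e)=0$ whenever $ep^j+c-1<0$. On the other hand, ghost components over $\Z_p[z]/z^2$ show that $[1+ez]=1+\sum_{j\ge0}V^j[ez]$ in $W(\mathbb F_p[z]/z^2)$. So $\kappa_{e,j}\equiv ep^j\bmod p^{j+1}$ for $j\ge0$. Taking $j$ large gives $\ell_e=0$.
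\end{proof}

\begin{proposition}\label{ext}
Let $\CT$ be a bounded $\CA$-torsor over $K$.

{\rm a)} The homomorphism $\Gal(K^{\rm sep}/K)\to\CA(k)$ defined by $\CT/\CA^\circ$ has finite image.

{\rm b)} If this homomorphism is trivial, then $\CT$ extends to $k[\![s]\!]$.
\end{proposition}

\begin{proof}
a) Let $K'\ne K$ be a finite Galois subextension of the field cut out by $\CT/\CA^\circ$. Let $u$ be its largest ramification break in the upper numbering. We claim that $u\le c-1$.

Write $s=g(s')$, with $s'$ a uniformizer of $K'$ and $g\in k[\![X]\!]$. The ring $B^\circ$ is strictly henselian, so $j_c$ extends to $K'$. This gives $s'(z)\in B^\circ$ with $g(s'(z))=s+s^cz$. We may assume $s'(0)=s'$. Normalize the valuation by $v(s)=1$. For $X\in\fm_C$ we have $v(g(X)-s)=\sum_\gamma v(X-\gamma s')$, where $\gamma$ runs through $\Gal(K'/K)$. Let $\mathbb D$ be the smallest closed disc around $s'$ which contains another conjugate $\gamma s'$. The formula for the Herbrand function gives $v(g(X)-s)\ge u+1$ on $\mathbb D$. If $u+1>c$, then $X\mapsto s'\big((g(X)-s)/s^c\big)$ is analytic on $\mathbb D$. It is the identity near $s'$, where $g$ is \'etale, hence on all of $\mathbb D$. But it sends $\gamma s'$ to $s'$. This proves the claim.

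Thus our homomorphism kills the $c$-th upper ramification group. By Deligne \cite{De}, the quotient of $\Gal(K^{\rm sep}/K)$ by this group is isomorphic to the corresponding quotient for the field $\breve\Q_p(p^{1/c})$. By Sen \cite{Sen}, the upper ramification groups of a totally ramified $p$-adic Lie extension of this field are open. So the image is finite.

b) Now $\CT$ comes from an $\CA^\circ$-torsor, which is again bounded and which we denote by the same letter. Suppose that $\CT/\CA_j$ extends to $k[\![s]\!]$. Since $H^2(\,\cdot\,,\alpha_p)$ vanishes on affine schemes, the extension lifts to a torsor $\CT'$ under $\CA^\circ/\CA_{j+1}$. The isomorphisms $\CT'_K\to\CT/\CA_{j+1}$ which lift the given identification modulo $\CA_j$ form a torsor $\mathcal Q$ under $\CA_j/\CA_{j+1}$. This torsor is bounded, because the pull-back of the given identification extends from $B$ to $B^\circ$. By Lemma \ref{witt}, its push-out to a product of groups $\Theta_{m,n}$ extends to $k[\![s]\!]$. The reduction $\mathcal Q$ of this push-out then extends as well. Hence $\CT/\CA_{j+1}$ extends, and we conclude by induction.
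\end{proof}

\section{A regularity theorem}

\subsection{Statement}

\begin{theorem}\label{reg}
Assume $p>\dim G+1$. Let $(R,\fm)$ be a normal complete Noetherian local $k$-algebra with residue field $k$, of dimension $n=|S|\ge3$. Suppose that its punctured spectrum $U$ carries a versal display $U\to\CD_S$. Suppose also that the line bundles on $U$ given by the characters of $\bH$ are $p$-power torsion. Then $R$ is regular.
\end{theorem}

\subsection{Proof}
We construct a formal polydisc through the closed point, and show that it is all of $\Spec R$.

\smallskip
\emph{Step 1: The frame bundle.}
Let $\wt U=U\times_{\CD_S}\bY_S$. It is an $\bH$-torsor over $U$, and a normal integral scheme. Put $\wt V=\Spec\Gamma(\wt U,\CO)$. This is an affine $R$-scheme with an action of $\bH$, and its restriction to $U$ is $\wt U$. The Frobenius of $\bY_S$ is flat. By flat base change, the equivariant map $\wt V\to\bY_S$ is relatively perfect, hence formally \'etale.

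Let $R^+$ be the absolute integral closure of $R$, with punctured spectrum $U^+$. By Hochster and Huneke \cite{HH}, every system of parameters of $R$ is a regular sequence on $R^+$. As $n\ge3$, this gives $\Gamma(U^+,\CO)=R^+$ and $H^1(U^+,\CO)=0$. The line bundles in the statement are trivial on the perfect scheme $U^+$. Since $\bH$ is pro-solvable, $\wt U$ has a section over $U^+$. We obtain a point $\iota\in\wt V(R^+)$. Let $v\in\wt V(k)$ be its reduction, and let $y\in\bY_S(k)$ be the image of $v$.

The map $\bH\times U^+\to\wt U$ is integral and surjective. Since $\wt U$ is normal, the minimal polynomial of a global function on the source has coefficients in $\Gamma(\wt U,\CO)$. So $\bH\times\Spec R^+\to\wt V$ is integral and surjective too. This has two consequences.
\begin{itemize}
\item[(i)] Every point of $\wt V$ is an $\bH$-translate of a generization of $v$.
\item[(ii)] Every point of $\wt V(O_C)$ on which $\fm$ vanishes lies in $\bH(O_C)\cdot v$. The same holds with $k$ in place of $O_C$.
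\end{itemize}

\smallskip
\emph{Step 2: Polydiscs.}
Let $A=k$ or $O_C$, and let $v'\in\wt V(A)$ have image $y'\in\bY_S(A)$. The family $y'(t)$ lifts uniquely to a point $v'(t)\in\wt V(A[\![t]\!])$ with $v'(0)=v'$. By Proposition \ref{slice}, this is a universal deformation of $v'$ in $[\wt V/\bH]$. It gives a homomorphism $\psi_{v'}\colon R\to A[\![t]\!]$. We write $\psi=\psi_v\colon R\to\Lambda=k[\![t]\!]$. For $\tau\in\fm_C^n$, the same proposition shows that $v(\tau+t)$ is a universal deformation of $v(\tau)$.

Suppose that $\fm$ does not vanish on $v'\in\wt V(O_C)$. Over $C$ we are then deforming a point of $U=[\wt U/\bH]$. Universality gives the following.
\begin{itemize}
\item[(iii)] The derivations $\partial\psi_{v'}/\partial t_i|_{t=0}$ form a basis of $\mathrm{Der}_k(R,C)$.
\end{itemize}

Let $\gamma\colon R\to k[\![s]\!]$ be a local homomorphism with $\gamma(\fm)\ne0$. We call it an \emph{arc}. We claim:
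\begin{itemize}
\item[(iv)] For $c\gg0$, the map $j_c\gamma\colon R\to B^\circ$ lifts to a point of $\wt V(B^\circ)$.
\end{itemize}
Extend $\gamma$ to $R^+\to O_C$. Then $\iota$ gives a point $v_\gamma\in\wt V(O_C)$ above $\gamma$. By (iii), there are $f_1,\dots,f_n\in R$ such that the Jacobian $\delta$ of the $\psi_{v_\gamma}(f_i)$ at $0$ is non-zero. Choose $c$ with $s^c\in\delta^2O_C$. Newton's lemma gives $\tau\in(zB^\circ)^n$ with $\psi_{v_\gamma}(f_i)(\tau)=j_c\gamma(f_i)$ for all $i$. We now have two homomorphisms $R\to C[\![z]\!]$ which agree modulo $z$ and on the $f_i$. If they agree modulo $z^r$, their difference modulo $z^{r+1}$ is a derivation which kills the $f_i$, and so it vanishes. Hence they are equal, and $v_\gamma(\tau)$ is the desired lift.

\smallskip
\emph{Step 3: We have $\psi(\fm)\ne0$.}
Assume that $\psi(\fm)=0$. By (ii), $y(\tau)$ lies in $\bH(O_C)\cdot y$ for all $\tau\in\fm_C^n$. So the $\bH$-stable ideal of functions vanishing on the orbit of $y$ vanishes on $y(t)$. By Proposition \ref{slice}, it vanishes on every $k[\![s]\!]$-point of $\bY_S$ through $y$. Hence it is zero, and the orbit map is flat by Lemma \ref{flat}. By (i), its image contains the image of $\wt V$. It follows that the base change of $y\colon\Spec k\to\CD_S$ to $\wt V$, and likewise to $U$, is an $\CA$-torsor. We denote it by $\CT$.

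Choose an arc $\gamma$. By (iv), the torsor $\gamma^*\CT$ over $K$ is bounded. By Proposition \ref{ext} a), we may replace $K$ by a finite extension, and $\gamma$ by the resulting arc, so that $\gamma^*\CT/\CA^\circ$ is trivial. We apply (iv) to the new arc. By Proposition \ref{ext} b), $\gamma^*\CT$ extends to $k[\![s]\!]$. The display over $K$ therefore extends to $k[\![s]\!]$, as a form of $y$. Trivializing its $\bH$-torsor, we get $y'\in\bY_S(k[\![s]\!])$ and a point $v'\in\wt U(K)$ above $(\gamma,y')$.

This point is integral. Indeed, $v'=h\cdot v_\gamma$ for some $h\in\bH(C)$. All $\CA$-torsors over $O_C$ are trivial, so the images of $v'$ and $v_\gamma$ in $\bY_S$ both lie in $\bH(O_C)\cdot y$. Since $\CA(C)=\CA(k)$, we get $h\in\bH(O_C)$. Thus $v'\in\wt V(k[\![s]\!])$.

By (ii), we may assume that $v'$ reduces to $v$. By universality, $\gamma$ then factors through $\psi$. This contradicts $\gamma(\fm)\ne0$.

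\smallskip
\emph{Step 4: The map $\psi$ is finite.}
For $\tau\in\fm_C^n$, write $\psi(\tau)\colon R\to O_C$ for $\psi$ followed by evaluation at $\tau$. Let $\mathscr G$ be the group of automorphisms $\beta$ of the open unit polydisc over $C$ such that $\psi(\beta\tau)=\psi(\tau)$ for all $\tau$.

By Step 3 there is $\tau_0$ such that $\psi(\tau_0)$ does not kill $\fm$. The analytic set $\{\tau\mid\psi(\tau)=\psi(\tau_0)\}$ is discrete by (iii), hence countable. Again by (iii), an element of $\mathscr G$ which fixes $\tau_0$ is the identity near $\tau_0$, hence everywhere. So $\mathscr G$ is countable.

Now suppose that $\psi(\tau)$ kills $\fm$. By (ii), we have $v(\tau)=h\cdot v$ with $h\in\bH(O_C)$. Both $h^{-1}v(\tau+t)$ and $v(t)$ are universal deformations of $v$ over $O_C$. Hence $\psi(\tau+\alpha(t))=\psi(t)$ for an automorphism $\alpha$ of $O_C[\![t]\!]$ which fixes the origin. This shows that $\tau\in\mathscr G\cdot0$. So there are only countably many such $\tau$. If $\Lambda/\fm\Lambda$ had positive dimension, there would be uncountably many. Therefore $\Lambda$ is finite over $R$.

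\smallskip
\emph{Step 5: The map $\psi$ is an isomorphism.}
Both rings are domains of dimension $n$, so $\psi$ is injective. By (iii) it is unramified over $U$, and hence \'etale over $U$, as $R$ is normal. The punctured spectrum of $\Lambda$ is simply connected. Thus $R=\Lambda^A$ for a finite group $A$ which acts faithfully on $\Lambda$.

On the punctured spectrum, the display $y(t)$ is pulled back from $U$. So $A$ acts on it there, and this action extends to $\Spec\Lambda$, since $\bH$ is affine. By Lemma \ref{tame}, $A$ has order prime to $p$, and the characters of $\bH$ separate its elements. For each character, a $p$-power of the associated line bundle has an $A$-invariant generator, by hypothesis. So all these characters are trivial on $A$, and $A=1$. \qed

\section{Algebraization}

In this section we prove Theorem \ref{main}. By induction on $S$, we construct smooth proper stacks $X_S$ with versal displays $X_S\to\CD_S$, which satisfy c) and have the previously constructed $X_{S'}$ as their strata. By Lemma \ref{tame}, such stacks are tame and representable over $\CD_S$.

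\subsection{The spherical strata}\label{ss:sph}
Let $S$ be spherical. Let $P=P_S$ be the parahoric generated by $I$ and the $\sigma$-conjugates of the $s_i$, $i\in S$. Let $K_r\subset I$, $r\ge1$, be its principal congruence subgroups. We divide all $\bP_i$, $i\in S$, and all $\bI_i$ by their reduced subgroups with perfection $K_r$. This gives smooth algebraic stacks $\CD_{S,r}$ of finite type, with $\CD_S=\varprojlim\CD_{S,r}$. The proof of Proposition \ref{frob} applies to them, with the same curves. Hence their Frobenius is representable, so that their stabilizers are reduced, and the transition maps are relatively perfect.

By Lang's theorem, the map $(z_i)\mapsto(z_i^{-1}z_{i+1})$, where $z_{d+1}=\sigma(z_1)$, makes $(P/K_r)^d$ a torsor over itself under $(P/K_r)^\sigma$. It induces a finite \'etale torsor over the perfection of $\CD_{S,r}$, hence a torsor $\Delta_{S,r}\to\CD_{S,r}$. The perfection of $\Delta_{S,r}$ is the projective perfect scheme
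\[
\{(z_i)\in(P/I)^d\mid z_i^{-1}z_{i+1}\in P_{x_i}\text{ for }i\in S,\ \ z_i^{-1}z_{i+1}\in I\text{ for }i\notin S\}.
\]
So $\Delta_{S,r}$ has trivial stabilizers, and is a smooth projective scheme. The transition maps are \'etale universal homeomorphisms, hence isomorphisms. We call this scheme $\Delta_S$. Then $\CD_S=[\Delta_S/P^\sigma]$.

We define $X_S$ by the formula in Theorem \ref{main} b). It is a finite disjoint union of copies of $\Delta_S$. It is pro-\'etale over $\CD_S$, so its display is versal. For $S'\subset S$ we have $\Delta_S\times_{\CD_S}\CD_{S'}=P_S^\sigma\times^{P_{S'}^\sigma}\Delta_{S'}$, which gives the compatibility of strata.

It remains to see that $\CL$ is ample. Some combination $\mathcal M$ of the $\lambda_i(\chi)$ is ample on $(P/I)^d$, hence on $X_S$. For small rational $\varepsilon>0$, Lemma \ref{lb} shows that $\CL-\varepsilon\mathcal M$ is, on every stratum, a positive combination of the boundary divisors of that stratum. So it has non-negative degree on every curve, and $\CL$ is ample.

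\subsection{Thickening the boundary}\label{ss:thick}
Now let $n=|S|\ge3$, and suppose that $X_{S'}$ is constructed for all $S'\subsetneq S$. By (R), this covers all non-spherical $S$. Let $\partial=\sum_{i\in S}D_i\subset\CD_S$.

Glue the $X_{S'}$ along their strata. Push-outs along closed immersions exist for Deligne--Mumford stacks, and torsors glue along them, cf.\ \cite{AHHR}. We obtain a proper tame stack $Z$ with a map $f\colon Z\to\partial$. By Proposition \ref{slice}, its completed local rings are quotients of $k[\![t]\!]$ by a product of coordinates, and $Z\times_{\partial}\CD_{S'}=X_{S'}$. The class $\CL$ is ample on the coarse space of $Z$, since it is ample on each component.

\begin{lemma}
The map $f\colon Z\to\partial$ is relatively perfect.
\end{lemma}

\begin{proof}
Filter $\CO_\partial$ and $\CO_Z$ by the ideals of the unions of strata with $|S'|\le j$. The graded pieces are sums of line bundles on strata, namely the ideal sheaves of their boundaries. Consider the filtered map $f^*F_*\CO_\partial\to F_*\CO_Z$. Since the strata are versal, the pull-back of each graded piece of $F_*\CO_\partial$ maps isomorphically to the corresponding piece of $F_*\CO_Z$. As $f^*$ is right exact, the map is an isomorphism.
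\end{proof}

Put $Z_r=Z\times_{\CD_S,F^r}\CD_S$, viewed over $\CD_S$ by the second projection. By Proposition \ref{frob} it is finite over $Z$, so it is a proper Deligne--Mumford stack. By the lemma, the map $(z,\delta)\mapsto(Fz,\delta)$ identifies $Z_r$ with the preimage of the divisor $p^r\partial$ in $Z_{r+1}$. Hence $\fX=\varinjlim Z_r$ is a Noetherian formal stack, in which $Z$ is the preimage of $\partial$.

The projection $Z_{r+1}=Z_r\times_{\CD_S,F}\CD_S\to Z_r$, followed by the inclusion, is the Frobenius of $Z_{r+1}$. Thus the display on $\fX$ is versal, and $\fX$ is regular of dimension $n$. Conversely, the formula for $Z_r$ shows that $\fX$ is the only versal formal thickening of $Z$ along $\partial$.

No stabilizer of $\fX$ contains a pseudo-reflection. Indeed, its fixed locus would meet a component of $Z$ in codimension $\le1$, contrary to c).

\subsection{Filling in the interior}
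By Lemma \ref{lb}, there is a divisor $D=\sum_{i\in S}n_iD_i$ on $\fX$, with all $n_i>0$, such that $\CO(D)$ descends to an ample line bundle on the coarse space of $Z$. Let $h$ be its canonical section. Write $\CE(r)=\CE\otimes\CO(rD)$.

\begin{lemma}\label{fin}
Let $\CE$ be a vector bundle on $\fX$. Then $H^0(\fX,\CE(r))$ is finite-dimensional, vanishes for $r\ll0$, and surjects onto $H^0(D,\CE(r))$ for $r\gg0$.
\end{lemma}

\begin{proof}
The stack $D$ is tame and Cohen--Macaulay of pure dimension $n-1\ge2$, and its coarse space is projective. The direct image of $\CE|_D$ on the coarse space is maximal Cohen--Macaulay. So $H^0(D,\CE(r))$ and $H^1(D,\CE(r))$ vanish for $r\ll0$, and the second also vanishes for $r\gg0$. Passing to the limit over the multiples of $D$, we see that $H^0(\fX,\CE(r))$ and $H^1(\fX,\CE(r))$ vanish for $r\ll0$. By the sequences
\[
0\to\CE(r-1)\xrightarrow{\,h\,}\CE(r)\to\CE(r)|_D\to0,
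\]
they are finite-dimensional for all $r$. For $r\gg0$, the maps $H^1(\fX,\CE(r-1))\to H^1(\fX,\CE(r))$ are surjective. They are therefore eventually bijective, which gives the last assertion.
\end{proof}

Put $\mathscr R=\bigoplus_{r\ge0}H^0(\fX,\CO(r))$. In large degrees, $\mathscr R/h^m$ agrees with the section ring of $mD$. Hence $\mathscr R$ is finitely generated, and the completion of $\mathrm{Proj}\,\mathscr R$ along $h=0$ is the coarse space of $\fX$. In the same way, each $\bigoplus_r H^0(\fX,\CE(r))$ is a finite $\mathscr R$-module. Let $\bar X$ be the normalization of $\mathrm{Proj}\,\mathscr R$, with any isolated points removed. It is normal and projective of pure dimension $n$, and it has the same completion along the ample divisor $\bar D=\{h=0\}$.

By Artin approximation, a neighborhood $\bar U$ of $\bar D$ has only tame quotient singularities. Its complement is proper and affine, hence finite. Any such $\bar U$ is the coarse space of a unique smooth tame Deligne--Mumford stack $U$ with trivial stabilizers in codimension $1$, its \emph{canonical stack} \cite{Vi,Sa}. The completion of $U$ along $\bar D$ is $\fX$. Indeed, both are regular and agree with their common coarse space in codimension $1$, so they are identified by purity of the branch locus.

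\begin{proposition}\label{lef}
For every such $\bar U$, the display on $\fX$ extends uniquely to a display on $U$. This display is versal, and the preimage of $\partial$ is $Z$.
\end{proposition}

\begin{proof}
A vector bundle on a neighborhood of $D$ in $U$ has a reflexive direct image $\mathcal F$ on $\bar X$. This has depth $\ge2$ at closed points, so $H^i(\bar X,\mathcal F(-r))=0$ for $i\le1$ and $r\gg0$. Hence completion along $D$ is fully faithful on such bundles.

Conversely, let $\CE$ be a vector bundle on $\fX$. Its graded module of sections gives a coherent sheaf on $\bar X$. The reflexive hull of the pull-back of this sheaf to $U$ has completion $\CE$, and so is locally free near $D$. A torsor under a linear algebraic group is given by a vector bundle together with a line subbundle of an associated bundle. So such torsors also extend from $\fX$ to the complement of a finite set in $U$.

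If the group is smooth, connected and solvable, the torsor extends to all of $U$. Indeed, $\Pic$ and $H^1(\CO)$ vanish on the punctured spectrum of a regular local ring of dimension $\ge3$, so the torsor is trivial near each missing point. We apply this to the finite type quotients of $\bH$. The transition maps and the equivariant map to the affine scheme $\bY_S$ are given by sections of vector bundles, so they extend uniquely. This gives the display.

Every divisor of $\bar X$ meets $\bar D$. Hence the preimage of $\partial$ has no components other than those of $Z$. Finally, the relative Frobenius $U\to U\times_{\CD_S,F}\CD_S$ is a map between finite locally free $U$-schemes of the same degree. Its determinant does not vanish along $D$, so it vanishes nowhere.
\end{proof}

\begin{proposition}
The variety $\bar X$ has only tame quotient singularities.
\end{proposition}

\begin{proof}
Let $M_1,\dots,M_r$ be the line bundles given by generators of the character group of $\bH$. By Lemma \ref{lb}, they are torsion on $U\smallsetminus D$. Kummer theory gives a finite \'etale torsor $U'\to U\smallsetminus D$, under a group $Q$ of order prime to $p$, on which they are $p$-power torsion. By Lemma \ref{tame}, $U'$ has trivial stabilizers. It is finite over $\bar U\smallsetminus\bar D$, so it is a scheme.

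Let $V'$ be the normalization of $\bar X\smallsetminus\bar D$ in $U'$. Theorem \ref{reg} applies to the completed local rings of $V'$ at the finitely many points outside $U'$. Hence $V'$ is smooth, and $\bar X\smallsetminus\bar D=V'/Q$.
\end{proof}

We now let $X_S$ be the canonical stack of $\bar X$, and apply Proposition \ref{lef} with $\bar U=\bar X$. The class $\CL$ is a positive multiple of $\bar D$, so it is ample. This completes the induction.

\subsection{Uniqueness and functoriality}
Let $X'$ be a second solution. Suppose that its strata are identified with those of $X$ for all $S'\subsetneq S$, where $S$ is not spherical. By \S\ref{ss:thick}, this identification extends uniquely to the completions along the boundary. By the first paragraph of the proof of Proposition \ref{lef}, the section ring of the ample divisor $D$ on $X'_S$ is $\mathscr R$. So the coarse spaces agree. By c) and Lemma \ref{tame}, both stacks are canonical. The displays agree by Proposition \ref{lef}. This proves uniqueness.

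Let $\Gamma'\subset\Gamma$ have finite index. By induction, the boundary for $\Gamma'$ is finite \'etale over $Z$. This cover lifts to $\fX$. Regarded as a vector bundle with an algebra structure, it extends to a neighborhood of $D$. By purity of the branch locus, it extends to $X_S$. The resulting cover satisfies a), b) and c) for $\Gamma'$, so it is the stratum of $X_{\Gamma'}$ by uniqueness. This concludes the proof of Theorem \ref{main}. \qed

\section{Igusa varieties}\label{s:ig}

\subsection{Short words from Newton points}
An element $w$ of the affine Weyl group is \emph{$\sigma$-straight} if $\ell((w\sigma)^n)=n\ell(w)$ for all $n\ge1$. In that case $\ell(w)=\langle2\rho,\nu_{\dot w}\rangle$. The geometric argument in the next proof is that of He and Nie \cite{HN}.

\begin{lemma}\label{straight}
If $[b]$ satisfies \eqref{slope}, there is a $\sigma$-straight element $w$ with $\dot w\in[b]$ which has a short reduced word.
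\end{lemma}

\begin{proof}
The class $[b]$ contains a representative of some element $w'$ of the affine Weyl group, cf.\ \cite{He}. The isometry $w'\sigma$ acts on an affine subspace $E$ as a translation by a vector $\nu$, with $\|\nu\|=\|\nu_b\|<1$. Choose $e\in E$ such that every root hyperplane through $e$ contains $E$. After $\sigma$-conjugating $w'$, we may assume that $e\in\bar\ba$. Let $W_e$ be the stabilizer of $e$. There is $w\in W_ew'$ such that $\ba$ and $w\sigma(\ba)$ lie on the same side of each root hyperplane containing $E$.

The map $w\sigma$ still translates $E$ by $\nu$. The hyperplanes which separate $\ba$ from $(w\sigma)^n\ba$ are exactly those crossed by the segment $[e,e+n\nu]$. Hence $w$ is $\sigma$-straight. It has the same Newton point as $w'$. Since $G$ is simply connected, $\dot w\in[b]$.

Choose $x\in\ba$ close to $e$, and then a general point $x'$ close to $w\sigma(x)$. The segment $[x,x']$ crosses one wall at a time, and so defines a reduced word $w=s_1\cdots s_d$. Its crossing points have the form $s_1\cdots s_{i-1}(x_i)$, with $x_i$ in the interior of the wall of $s_i$. The norm is invariant under the Weyl group and under $\sigma$. Therefore
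\[
\textstyle\sum_i\|x_i-x_{i+1}\|\le\|x-x'\|+\|x'-w\sigma(x)\|<1.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{igusa}}
Take the word of Lemma \ref{straight}. By \eqref{slope}, its length $d=\langle2\rho,\nu_b\rangle$ is less than the number of positive roots. So (P) holds.

By strong approximation, $G(\Q_p)$ acts transitively on $\eG(\Q)\backslash\eG(\A_f)/K^p$. The stabilizers are cocompact lattices $\Gamma$, and they are torsion-free since $K^p$ is neat. Put $X_{K^p}=X_\Gamma$. The data in Theorem \ref{main} b) depend only on the $G(\Q_p)$-space $\Gamma\backslash G(\Q_p)$. So uniqueness and functoriality give a).

For b), let $y=(\dot s_i)$, and take $b=\dot w$ to be the product of its components. Since $w$ is $\sigma$-straight, $I\dot wI$ is a single $I$-$\sigma$-conjugacy class, cf.\ \cite[Thm.~5.1]{HR}. As the word is reduced, $\bH(k)$ acts transitively on the $k$-points of the affine scheme $\prod(\bP_i\smallsetminus\bI_i)$. As in Lemma \ref{flat}, the orbit map is then faithfully flat onto this scheme. So the open stratum of $\CD$ is the classifying stack of $\CA$, and $\CA(k)=I(k)\cap J_b(\Q_p)$.

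We thus have an $\CA$-torsor over the open stratum $X^\circ$ of $X_{K^p}$. Its quotient by $\CA^\circ$ is the desired pro-\'etale torsor. The coarse space of $X^\circ$ is the complement of an ample divisor, so it is affine. At a pro-$p$ level the stabilizers are trivial, by Lemma \ref{tame}. These levels are finite over the coarse space, and hence are smooth affine varieties of dimension $d$.

For c), the hypothesis implies that every $\sigma$-orbit of simple reflections occurs in the word. Hence the groups $P_{\{i\}}^\sigma$ generate $G(\Q_p)$. The curve $\Delta_{\{i\}}$ is connected by \cite{BR}, and its boundary is $P_{\{i\}}^\sigma/I^\sigma$. So $X_\emptyset$ lies in a single connected component of $X_{K^p}$. By ampleness and Lemma \ref{lb}, every component of a stratum of positive dimension meets the boundary of that stratum. Hence every component of $X_{K^p}$ meets $X_\emptyset$. \qed

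\begin{thebibliography}{99}
\bibitem{AHHR} J. Alper, J. Hall, D. Halpern-Leistner, D. Rydh, \emph{Artin algebraization for pairs with applications to the local structure of stacks and Ferrand pushouts}, Forum Math. Sigma 12 (2024).
\bibitem{AS} A. Andreotti, Y.-T. Siu, \emph{Projective embedding of pseudoconcave spaces}, Ann. Scuola Norm. Sup. Pisa 24 (1970).
\bibitem{BST} B. Bakker, A. Shankar, J. Tsimerman, \emph{Integral canonical models of exceptional Shimura varieties}, arXiv:2405.12392.
\bibitem{BR} C. Bonnaf\'e, R. Rouquier, \emph{On the irreducibility of Deligne--Lusztig varieties}, C. R. Math. Acad. Sci. Paris 343 (2006).
\bibitem{Bu1} O. B\"ultel, \emph{Construction of abelian varieties with given monodromy}, Geom. Funct. Anal. 15 (2005).
\bibitem{Bu2} O. B\"ultel, \emph{Shimura varieties modulo $p$ with many compact factors}, arXiv:0808.4091.
\bibitem{BP} O. B\"ultel, G. Pappas, \emph{$(G,\mu)$-displays and Rapoport--Zink spaces}, J. Inst. Math. Jussieu 19 (2020).
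\bibitem{CS} A. Caraiani, P. Scholze, \emph{On the generic part of the cohomology of compact unitary Shimura varieties}, Ann. of Math. 186 (2017).
\bibitem{DHKZ} P. Daniels, P. van Hoften, D. Kim, M. Zhang, \emph{Igusa stacks and the cohomology of Shimura varieties}, arXiv:2408.01348; part II, arXiv:2603.24921.
\bibitem{De} P. Deligne, \emph{Les corps locaux de caract\'eristique $p$, limites de corps locaux de caract\'eristique $0$}, in: Repr\'esentations des groupes r\'eductifs sur un corps local, Hermann, 1984.
\bibitem{FS} L. Fargues, P. Scholze, \emph{Geometrization of the local Langlands correspondence}, arXiv:2102.13459.
\bibitem{Gl} I. Gleason, \emph{On the geometric connected components of moduli spaces of $p$-adic shtukas and local Shimura varieties}, arXiv:2107.03579.
\bibitem{SGA2} A. Grothendieck, \emph{Cohomologie locale des faisceaux coh\'erents et th\'eor\`emes de Lefschetz locaux et globaux (SGA 2)}, North-Holland, 1968.
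\bibitem{He} X. He, \emph{Geometric and homological properties of affine Deligne--Lusztig varieties}, Ann. of Math. 179 (2014).
\bibitem{HN} X. He, S. Nie, \emph{Minimal length elements of extended affine Weyl groups}, Compos. Math. 150 (2014).
\bibitem{HR} X. He, M. Rapoport, \emph{Stratifications in the reduction of Shimura varieties}, Manuscripta Math. 152 (2017).
\bibitem{HH} M. Hochster, C. Huneke, \emph{Infinite integral extensions and big Cohen--Macaulay algebras}, Ann. of Math. 135 (1992).
\bibitem{HS} P. van Hoften, J. Sempliner, \emph{A geometric Jacquet--Langlands correspondence for Shimura varieties}, arXiv:2609.08549.
\bibitem{Ka} K. Kato, \emph{A generalization of local class field theory by using $K$-groups III}, J. Fac. Sci. Univ. Tokyo 29 (1982).
\bibitem{Ku} E. Kunz, \emph{Characterizations of regular local rings of characteristic $p$}, Amer. J. Math. 91 (1969).
\bibitem{MY} K. Madapusi, A. Youcis, \emph{On canonicity for integral models of Shimura varieties with hyperspecial level}, arXiv:2604.06442.
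\bibitem{Ma} E. Mantovan, \emph{On the cohomology of certain PEL-type Shimura varieties}, Duke Math. J. 129 (2005).
\bibitem{Mu} G. Mustafin, \emph{Non-Archimedean uniformization}, Math. USSR Sbornik 34 (1978).
\bibitem{PR} G. Pappas, M. Rapoport, \emph{$p$-adic shtukas and the theory of global and local Shimura varieties}, Camb. J. Math. 12 (2024); arXiv:2106.08270.
\bibitem{Pa} A. Partofard, \emph{Igusa stack for some exceptional Shimura varieties}, arXiv:2512.13649.
\bibitem{Ro} H. Rossi, \emph{Attaching analytic spaces to an analytic space along a pseudoconcave boundary}, in: Proc. Conf. Complex Analysis (Minneapolis, 1964), Springer, 1965.
\bibitem{Sa} M. Satriano, \emph{The Chevalley--Shephard--Todd theorem for finite linearly reductive group schemes}, Algebra Number Theory 6 (2012).
\bibitem{Sch} P. Scholze, \emph{$p$-adic geometry}, Proc. ICM 2018, vol. I.
\bibitem{Sen} S. Sen, \emph{Ramification in $p$-adic Lie extensions}, Invent. Math. 17 (1972).
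\bibitem{Vi} A. Vistoli, \emph{Intersection theory on algebraic stacks and on their moduli spaces}, Invent. Math. 97 (1989).
\bibitem{XZ} L. Xiao, X. Zhu, \emph{Cycles on Shimura varieties via geometric Satake}, arXiv:1707.05700.
\end{thebibliography}

\end{document}
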